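\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{fullpage,amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\newtheorem*{question}{Question}

\newcommand{\E}{\mathop{\mathbb{E}}}
\newcommand{\bits}{\{0,1\}}
\newcommand{\probe}{\mathtt{Probe}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\pub}{\mathrm{pub}}
\newcommand{\Pat}{P\v{a}tra\c{s}cu}

\title{Tight Bounds for Succinct Text Indexing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Given a text $T\in\bits^n$, the text indexing problem asks for a data structure that decides whether a query pattern occurs in $T$. The FM-index of Ferragina and Manzini~\cite{FM05}, equipped with \Pat's rank structure~\cite{Pat08}, takes $n+n/\log^C n$ bits for any constant $C$. It spends $O(m)$ memory accesses on a pattern of length $m$, although the pattern fills only about $m/\log n$ words.

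We show that this cost can be reduced by a factor of $\log\log n$ and no more. For $4\log n\le m\le\poly\log n$ and every sufficiently large constant $C$, the optimal query time for patterns of length at most $m$ is $\Theta(m/\log\log n)$ in the cell-probe model with word size $\Theta(\log n)$. The lower bound assumes nothing about how the text is encoded. We also prove a trade-off between redundancy and query time. It shows that in external memory with blocks of $n^{1/100}$ bits, no index of $n+o(n)$ bits attains the I/O bound of the String B-tree.
\end{abstract}

\section{Introduction}

Given a text $T\in\bits^n$, a \emph{text index} is a data structure that supports
\begin{itemize}
\item \texttt{occurs}($P$): decide whether the pattern $P$ is a substring of $T$.
\end{itemize}
This is the most basic query in string processing. A lower bound for it also applies to counting the occurrences of $P$ and to locating one of them.

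The classic solutions, suffix trees and suffix arrays, take $O(n\log n)$ bits. Grossi and Vitter~\cite{GV05} and Ferragina and Manzini~\cite{FM05} reduced the space to $O(n)$ bits; see~\cite{NM07} for a survey. The information-theoretic minimum is $n$ bits, and an index of $n+r$ bits is said to have \emph{redundancy} $r$. The FM-index~\cite{FM05} stores the Burrows--Wheeler transform of $T$ and answers a query with two rank operations per pattern character. With \Pat's rank structure~\cite{Pat08}, it has redundancy $n/\log^Cn$ for any constant $C$, and query time $O(m)$ for patterns of length $m$ (see also~\cite{SW19}).

The weakness of the FM-index is that each character sends the search to a new place in memory. With words of $w$ bits, comparing $P$ with a piece of plain text takes only $O(1+m/w)$ accesses. The gap has motivated work in main memory~\cite{HOK23}, and it is wider on disk, where $w$ is the block size~\cite{GMC13}. To our knowledge, no earlier lower bound says that any part of this gap is necessary when the index may encode $T$ arbitrarily.

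\begin{question}
How many pattern characters can an index with redundancy $n/\poly\log n$ process per memory access?
\end{question}

\paragraph{Our contribution.}
The answer is $\Theta(\log\log n)$. Throughout the paper, $n$ is sufficiently large and $w\ge\log n$. We let $t\ge1$ bound the query time for patterns of length at most $2\log n$, and $t_m\ge1$ bound the query time for patterns of length exactly $m$. We write
\[
K:=mwt.
\]

\begin{theorem}\label{thm_main}
Let $m\ge4\log n$ and $K\le n^{1/30}$. Every text index with redundancy $r\le n/K^{20}$ has $t_m=\Omega(m/\log K)$ in the cell-probe model with word size $w$.
\end{theorem}

A variant of the FM-index attains this bound.

\begin{theorem}\label{thm_upper}
Let $C\geq 1$ be a constant and $w\le2^{\sqrt{\log n}}$. There is an index with redundancy at most $n/w^C$ that counts the occurrences of any pattern of length $m\le\sqrt n$ with $O(1+m/\log w)$ probes.
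\end{theorem}

If $t\le m$, then $K\le m^2w$. The two theorems therefore give the following.

\begin{corollary}
Let $a\ge1$ and $C>40a+20$ be constants, let $w=\Theta(\log n)$, and let $4\log n\le m=O(\log^an)$. With $n+n/\log^Cn$ bits of space, the optimal worst-case query time for patterns of length at most $m$ is $\Theta(m/\log\log n)$.
\end{corollary}

An index that processes more than about $\log n$ characters per probe needs much more redundancy than Theorem~\ref{thm_main} gives.

\begin{theorem}\label{thm_trade}
There is a constant $\delta>0$ such that every text index with $K\le n^{1/30}$ and $m/w\le t_m\le\delta m/\log n$ has redundancy
\[
r=\Omega\left(\frac nt\cdot\frac{m}{w\,t_m}\right).
\]
\end{theorem}

In this range, handling long patterns in $O(m/w)$ probes forces $rt=\Omega(n)$. For example, take blocks of $w=n^{1/100}$ bits. The String B-tree~\cite{FG99} on a packed text answers every query with $O(1+m/w)$ I/Os. Theorem~\ref{thm_trade} with $m=w$ shows that any index with this guarantee takes $(1+\Omega(1))n$ bits.

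Both lower bounds use patterns of two lengths, one slightly above $\log n$ and one equal to $m$. They do not cover structures that answer only long patterns. We have not optimized the exponents $20$ and $1/30$, and we do not determine the query time at every value of $r$.

Section~\ref{sec_overview} outlines the argument. Theorem~\ref{thm_main} is proved in Sections~\ref{sec_lower} and~\ref{sec_analysis}, Theorem~\ref{thm_trade} in Section~\ref{sec_trade}, and Theorem~\ref{thm_upper} in Appendix~\ref{app_upper}.

\subsection{The cell-probe model}

In the cell-probe model~\cite{Yao81}, an index maps $T$ to a memory $M\in\Sigma^s$, where $\Sigma=\bits^w$ and $sw=n+r$. Each pattern $P$ has a deterministic decision tree, which we call \emph{the query $P$}. It probes cells adaptively and then accepts or rejects. On $M$, it must accept exactly when $P$ occurs in $T$. The query time is the depth of the tree, and computation is free. We will also run the trees on memories that encode no text. There they keep their depth but may answer arbitrarily. Logarithms are in base two.

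\subsection{Related work}

Earlier lower bounds for substring search concern \emph{systematic} structures, which keep $T$ verbatim next to $r$ extra bits. Demaine and L\'opez-Ortiz~\cite{DL03} proved one for locating a pattern. G\'al and Miltersen~\cite{GM07} treated our decision problem, and proved $(r+1)t=\Omega(n/\log n)$ for $t$ bit probes and patterns of length $\Theta(\log n)$. Such a bound is false for general structures: as Sinha and Weinstein~\cite{SW19} show, the FM-index achieves an exponentially better trade-off. Theorem~\ref{thm_trade} says that a linear trade-off does hold for general structures that are fast on long patterns.

For general encodings, the closest result is due to Golynski~\cite{Gol09}. It applies to structures that both locate occurrences and extract substrings by position, and it uses the fact that these operations invert each other. Our queries neither take nor return positions. We do borrow his idea of examining the queries that get stuck at a deleted cell. Recently, Kempa and Kociumaka~\cite{KK26} proved an $\Omega(\log\log n/\log\log\log n)$ bound for a different query, suffix array access, which holds even with $O(n)$ bits.

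One step of our proof replaces the memory by a partly fixed, otherwise uniform one. This is a form of presampling~\cite{Unr07,CDGS18}, and it is close to Viola's connection between storing and sampling~\cite{Vio12}. Alekseev et al.~\cite{AGM25} use bounds on the average number of queries that probe a cell in their lower bound for permutations, and we need such a bound as well.

\subsection{Liu and Yu's technique}

Our starting point is the lower bound of Liu and Yu~\cite{LY20} for range minimum queries. Following \Pat{} and Viola~\cite{PV10}, they \emph{publish} the cells probed by a set $Q_\pub$ of queries, and show that the hard queries must probe some of these cells. Otherwise the same information would be stored twice.

They add two ideas. First, the hard queries depend on the input: they are the stored points themselves. A decoder that lacks a few cells finds most of them by trying every query. Second, they change or encode only the $\ell$-th probe of an adaptive algorithm. Its address is determined by the earlier probes, so only its content carries information.

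Both ideas suit text indexing. A random long pattern is easy to reject, and the hard patterns are those that occur in $T$. Their round elimination, however, multiplies the number of published bits by $\poly(w)$ in each round. At redundancy $n/\poly\log n$ it ends after $O(1)$ rounds and yields only a constant. We will publish once and obtain the whole bound from that round.

\section{Our Technique}\label{sec_overview}

Suppose for now that the memory is uniformly random. Take a pattern $P$ of length $m$ that occurs in the text, and cut it into $\Theta(m/\log n)$ pieces of length about $2\log n$. The presence of a piece $Y$ can be checked in two ways. One can ask the query $P$, or one can ask \emph{short} queries on the substrings of $Y$ of length $\log n+O(\log K)$. A typical fixed $Y$ passes the second check with polynomially small probability. Its presence thus imposes $\Omega(\log n)$ bits of constraint on the memory.

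One cell can account for only $O(\log K)$ of these bits. There are just $n\cdot\poly(K)$ short queries, so a typical cell is reached by $\poly(K)$ of them. As its content varies, only $\poly(K)$ pieces can appear or disappear. Moreover, the query $P$ has to probe the cells that matter for $Y$. If it skipped one, we could change that cell and get a memory in which $P$ occurs but its substring $Y$ does not. So $P$ makes $\Omega(\log n/\log K)$ probes for each piece.

The main difficulty is to add these bounds, since one cell could serve many pieces. We call a cell \emph{near} $Y$ if the short queries of $Y$ probe it with probability more than $n^{-1/4}$ on a random memory. This depends on the string $Y$ and not on the actual memory. The pieces of $P$ are almost independent random strings, so they share essentially no near cells. On the other hand, a general lemma on decision trees shows that the near cells alone carry $\Omega(\log n)$ bits of the constraint.

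Finally, the real memory is not uniform. We phrase everything that we need from the correctness of the index as one small random experiment. After publishing the cells read in many runs of it, one more run cannot tell the remaining cells from uniform ones.

\section{Lower Bound for Succinct Text Indexing}\label{sec_lower}

This section proves Theorem~\ref{thm_main}. Let $T$ be uniformly random, and let $M$ be its memory. We first record two properties of this distribution.

\begin{fact}\label{fact_text}
\begin{enumerate}
\item[(a)] Take the length-$k$ substring of $T$ at a fixed position, and flip a fixed bit of it. The result occurs in $T$ with probability at most $n2^{-k}$.
\item[(b)] If $m\ge4\log n$, then with probability at least $1-2n^{-2}$ no substring of length $m-1$ is repeated in $T$. Moreover, $H(M)\ge n-2$.
\end{enumerate}
\end{fact}
\begin{proof}
The XOR of two substrings of equal length at distinct positions is uniform, even if they overlap. Union bounds give (a) and the first part of (b). If there is no repeat, we can recover $T$ from $M$ by chaining the accepted patterns of length $m$. Hence $H(T\mid M)\le1+n\cdot2n^{-2}\le2$.
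\end{proof}

We may assume $t_m\le m$. Set
\[
k:=\lceil\log(nK^4)\rceil,\qquad D:=4mt,\qquad g:=\lfloor m/2k\rfloor.
\]
Then $k\le2\log n$, $D\le K$, $Dw=4K$ and $g\ge m/(8\log n)$. A \emph{short query} is a query of length $k$. The \emph{pieces} $Y_1,\dots,Y_g$ of a string $P\in\bits^m$ are its first $g$ consecutive blocks of length $2k$.

Let $X$ be a string with $k\le|X|\le m$. Each length-$k$ substring $y$ of $X$ gives three \emph{tests} of $X$: the query $y$, the query $y$ with its first bit flipped, and the query $y$ with its last bit flipped. A memory \emph{certifies} $X$ if, for every such $y$, the first test accepts and the other two reject.

\begin{claim}\label{cl_unique}
In any memory, two certified strings of equal length that have the same length-$k$ substring at the same offset are equal.
\end{claim}
\begin{proof}
Suppose they differ to the right of the common substring, and take the first such position. The two length-$k$ substrings ending there differ only in their last bit. Each of them must then be both accepted and rejected. The left side is symmetric.
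\end{proof}

In Section~\ref{sec_pub} we define a random variable $Z$, which specifies a set of \emph{published} cells and their contents in $M$. Given $Z$, the \emph{resampled memory} $M^*$ agrees with $M$ on the published cells, and its other cells are independent and uniform. In the following definitions, $c$ ranges over the unpublished cells and all queries run on $M^*$.

The first group of definitions depends only on $Z$. Probabilities in it are conditioned on $Z$.
\begin{itemize}
\item A cell is \emph{heavy} if a uniformly random short query probes it with probability more than $2K^7/n$. Otherwise it is \emph{light}.
\item For $Y\in\bits^{2k}$, the set $N(Y)$ of cells \emph{near} $Y$ consists of the cells that the tests of $Y$ probe with probability more than $n^{-1/4}$.
\item $Y$ is \emph{unlikely} if it is certified with probability at most $n^{-1/4}$.
\item $P\in\bits^m$ is \emph{spread} if all its pieces are unlikely and no light cell is near two of its pieces.
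\end{itemize}
The second group also depends on $M^*$.
\begin{itemize}
\item A \emph{segment} is a certified string of length $2k$. A \emph{match} is a certified string $P$ of length $m$ such that the query $P$ accepts. The matches are our hard queries.
\item $\probe(P)$ is the set of cells probed by the query $P$.
\item $\rho_c(X)$ is the fraction of values $v\in\Sigma$ such that $X$ is certified after $v$ is written to cell $c$.
\end{itemize}
The \emph{weight} of a random set of strings is its expected size divided by $n$, the expectation being over $Z$ and $M^*$. A weight of $O(K^{-2})$ is \emph{negligible}.

We prove the next four lemmas in Section~\ref{sec_analysis}. The first two say that $M^*$ behaves like the index of a random text.

\begin{lemma}\label{lem_count}
The segments have weight at most $1+O(K^{-2})$. The matches have weight $1\pm O(K^{-2})$.
\end{lemma}

\begin{lemma}\label{lem_spread}
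Apart from a set of negligible weight, every match is spread and its tests probe no heavy cell.
\end{lemma}

The third says that the cells skipped by a long query hardly matter to its tests. The fourth says that no single cell matters much to a segment.

\begin{lemma}\label{lem_stable}
Apart from a set of negligible weight, every match $P$ has $\prod_{c\notin\probe(P)}\rho_c(P)\ge1/2$.
\end{lemma}

\begin{lemma}\label{lem_smooth}
Apart from a set of negligible weight, every segment $Y$ has $\rho_c(Y)\ge K^{-32}$ for all $c$.
\end{lemma}

We also need a statement about arbitrary decision trees, proved in Section~\ref{sec_tree}.

\begin{lemma}\label{lem_tree}
Suppose a decision tree of depth at most $D$ accepts a uniform memory with positive probability at most $\alpha$. Let $N$ be the set of cells that it probes with probability more than $\alpha$. For a memory $x$, let $\rho_c(x)$ be the fraction of values that make the tree accept when written to cell $c$ of $x$. If $x$ is uniform among the accepted memories, then
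\[
\E\sum_{c\in N}\log\frac1{\rho_c(x)}\ \ge\ \log\frac1{(D+1)\alpha}.
\]
\end{lemma}

We first derive the theorem from these lemmas.

\begin{proof}[Proof of Theorem~\ref{thm_main}]
For a segment $Y$, let
\[
\Phi(Y):=\sum_{c\in N(Y)}\log\frac1{\rho_c(Y)},\qquad\text{and let}\qquad\Psi:=\E\sum_{\text{segments }Y}\Phi(Y).
\]
Only the at most $D$ cells probed by the tests of $Y$ can have $\rho_c(Y)<1$, and each has $\rho_c(Y)\ge2^{-w}$. Thus $0\le\Phi(Y)\le4K$.

Call a match \emph{good} if it satisfies the conclusions of Lemmas~\ref{lem_spread} and~\ref{lem_stable}. The good matches have weight $1\pm O(K^{-2})$. For each fixed $j$, their $j$-th pieces are unlikely segments, and these pieces are distinct by Claim~\ref{cl_unique}.

\paragraph{Lower bound on $\Psi$.}
Fix $Z$ and an unlikely $Y$ that can be certified. Apply Lemma~\ref{lem_tree} with $\alpha=n^{-1/4}$ to the tree that runs the tests of $Y$. Conditioned on $Y$ being a segment, the expectation of $\Phi(Y)$ is at least $\log(n^{1/4}/(D+1))\ge\frac15\log n$. The unlikely segments have weight at least $1-O(K^{-2})$, so
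\begin{equation}\label{eqn_low}
\Psi\ge(1-o(1))\,\tfrac15\,n\log n.
\end{equation}

\paragraph{Upper bound on $\Psi$.}
Fix $j\in\{1,\dots,g\}$. By Lemma~\ref{lem_count}, the segments that are not the $j$-th piece of a good match have negligible weight. So do the exceptions in Lemma~\ref{lem_smooth}. Together they contribute $O(nK^{-2})\cdot4K=O(n)$ to $\Psi$.

Now let $Y_j$ be any other segment, and let $P$ be the good match whose $j$-th piece it is. A memory that certifies $P$ also certifies $Y_j$, so $\rho_c(Y_j)\ge\rho_c(P)$. Hence the cells outside $\probe(P)$ contribute at most $1$ to $\Phi(Y_j)$. Heavy cells contribute nothing, since the tests do not probe them. Every remaining cell contributes at most $32\log K$. Therefore
\[
\Psi\le O(n)+32\log K\cdot\E\sum_{\text{good }P}\bigl|\{c\in\probe(P)\cap N(Y_j):c\text{ is light}\}\bigr|.
\]

Since $P$ is spread, the sets on the right are disjoint for different $j$. Their sizes add up to at most $t_m$. Summing over $j$ gives
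\[
g\,(\Psi-O(n))\le(1+o(1))\,32\,n\,t_m\log K.
\]
With~\eqref{eqn_low}, this yields $t_m=\Omega(g\log n/\log K)=\Omega(m/\log K)$.
\end{proof}

\subsection{The near cells carry the constraint}\label{sec_tree}

Lemma~\ref{lem_tree} relates the probability of probing a cell to the effect of that cell, in the spirit of~\cite{OSSS05}. Its last step is Han's inequality.

\begin{proof}[Proof of Lemma~\ref{lem_tree}]
Let $\theta(x)$ be the probability that the tree accepts after all cells of $N$ in $x$ are resampled. Condition on the accepting leaf that $x$ reaches, and let $R$ be the set of cells on the path to it. After resampling, the memory is distributed as a uniform memory $U$ in which $R\setminus N$ has been overwritten with fixed values. If the tree does not probe $R\setminus N$ on $U$, the overwriting does not affect it. So it accepts with probability at most $\alpha+|R\setminus N|\,\alpha$. Averaging over the leaves gives $\E\theta(x)\le(D+1)\alpha$.

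Write $x_{-N}$ for the contents outside $N$, and $x_{-c}$ for the contents outside $c$. Given $x_{-N}$, the contents $x_N$ are uniform on a set of density $\theta(x)$. Given $x_{-c}$, the content $x_c$ is uniform on a set of density $\rho_c(x)$. By Jensen's inequality and the chain rule,
\begin{align*}
\log\frac1{(D+1)\alpha}&\le\E\log\frac1{\theta(x)}=|N|w-H(x_N\mid x_{-N})\\
&\le\sum_{c\in N}\bigl(w-H(x_c\mid x_{-c})\bigr)=\E\sum_{c\in N}\log\frac1{\rho_c(x)}.\qedhere
\end{align*}
\end{proof}

\subsection{Selecting the published cells}\label{sec_pub}

Although the matches depend on the memory, a random short string leads to one with probability $1/\poly(K)$. For $u\in\bits^k$ and a memory $x$, the \emph{scan from $u$} starts with $W=u$. While $|W|<m$, it asks the short query formed by the last $k-1$ bits of $W$ followed by $0$. It appends $0$ to $W$ if this query accepts, and appends $1$ otherwise. Finally it asks the remaining tests of $W$, and the query $W$. We denote the resulting string by $W(u,x)$.

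Every short query asked is a test of $W$, so a scan makes at most $3mt+t_m\le D$ probes. Every certified string that starts with $u$ is a prefix of $W(u,x)$.

Given a memory $x$ and a set of published cells, \emph{the experiment} is as follows.
\begin{enumerate}
\item Choose $u\in\bits^k$, $\ell\in\{1,\dots,D\}$ and $v\in\Sigma$ independently and uniformly.
\item Perform the scan from $u$ on $x$.
\item Let $x'$ be $x$ with $v$ written to the $\ell$-th distinct unpublished cell of this scan. If there is no such cell, let $x'=x$. Compute $W'=W(u,x')$ by simulation, without modifying $x$.
\item On $x$, ask the tests of $W'$ and the query $W'$.
\end{enumerate}
The experiment reads at most $3D$ cells of $x$. Its \emph{transcript} consists of $u,\ell,v$ and the addresses and contents read.

Let $q:=\lceil n/K^6\rceil$. We run the experiment $2q$ times on $M$ with independent random choices. After each run we publish the cells it has read. Let $Z_i$ be the list of the first $i$ transcripts.

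\begin{lemma}\label{lem_pub}
For some $i\in[q,2q)$, the variable $Z:=Z_i$ has the following properties.
\begin{enumerate}
\item[(a)] The joint distribution of $Z$ and the transcript of one more run changes by at most $K^{-7}$ in statistical distance if that run uses $M^*$ instead of $M$.
\item[(b)] $I(T;Z)=O(nK^{-5})$.
\item[(c)] The expected number of short queries that probe a heavy cell on $M^*$ is $O(ntK^{-3})$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) By Fact~\ref{fact_text}, the KL divergence of $M$ from the uniform distribution is $sw-H(M)\le r+2$. Compare our $2q$ runs with the same process on a uniform memory. In the latter, the unpublished cells remain uniform given the transcripts so far. Let $\kappa_i$ be the divergence between the two conditional distributions of transcript $i+1$ given $Z_i$, averaged over the real $Z_i$. Data processing and the chain rule give $\sum_{i<2q}\kappa_i\le r+2$. So some $i\in[q,2q)$ has $\kappa_i\le(r+2)/q\le2K^{-14}$. Pinsker's inequality gives (a).

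(b) The random choices are independent of $T$, and the runs read at most $2q\cdot3Dw=24qK$ bits.

(c) Let $\tau:=K^7/n$. Let $f(c)$ be the fraction of short queries that probe $c$ on $M$, and let $p(c):=\E[f(c)\mid Z]$. Define $p^*(c)$ in the same way for $M^*$. All sums below range over unpublished cells, and $z^+$ denotes $\max\{z,0\}$.

Each run asks the uniformly random short query $u$. So for fixed $T$, a cell with $f(c)>\tau$ stays unpublished with probability at most $(1-\tau)^q\le e^{-K}$. The values $f(c)$ of all cells add up to at most $t$. By convexity,
\[
\E\sum_c(p(c)-\tau)^+\le\E\sum_c(f(c)-\tau)^+\le te^{-K}.
\]
Next, consider the number of cells with $p^*(c)>p(c)$ that the query $u$ probes. It is a function of $Z$ and the transcript, with values in $[0,t]$. By (a), $\E\sum_c(p^*(c)-p(c))^+\le tK^{-7}$. A heavy cell has $p^*(c)\le2(p^*(c)-\tau)$, so
\[
\E\sum_{\text{heavy }c}p^*(c)\le2t(e^{-K}+K^{-7})=O(tK^{-7}).
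\]
Multiplying by $2^k\le2nK^4$ gives (c).
\end{proof}

\begin{corollary}\label{cor_transfer}
Fix one of the lengths $2k$ and $m$, and consider strings of that length.
\begin{enumerate}
\item[(a)] Let $\mathcal B$ be a set of strings determined by $Z$. The expected numbers of certified strings in $\mathcal B$ on $M$ and on $M^*$ differ by at most $2nK^{-3}$. For length $m$, this also holds if we count only the strings whose own query accepts.
\item[(b)] The strings certified by $M^*$ whose tests probe a heavy cell have negligible weight.
\end{enumerate}
\end{corollary}
\begin{proof}
Each number in (a) is $2^k$ times the probability that the prefix of $W$ of the given length is one of the strings counted. This event depends only on $Z$ and the transcript, and $2^kK^{-7}\le2nK^{-3}$. For (b), Claim~\ref{cl_unique} shows that a short query is a test of at most $3m$ certified strings of the given length. By Lemma~\ref{lem_pub}(c), the weight is $O(mtK^{-3})=O(K^{-2})$.
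\end{proof}

\section{Analyzing the Resampled Memory}\label{sec_analysis}

We now prove the four deferred lemmas. A \emph{window} is one of the $n-m+1$ substrings of $T$ of length $m$.

\begin{proof}[Proof of Lemma~\ref{lem_count}]
On $M$, at most $n$ short queries accept. By Claim~\ref{cl_unique}, $M$ certifies at most $n$ strings of each length.

Every window is accepted by its own query. It fails to be certified only if one of its at most $2m$ flipped tests occurs in $T$. By Fact~\ref{fact_text}(a), this has probability at most $2mn2^{-k}\le K^{-3}$. Hence
\begin{equation}\label{eqn_uncert}
\E[\text{number of windows not certified by }M]\le nK^{-3}.
\end{equation}
By Fact~\ref{fact_text}(b), the windows are distinct with probability $1-O(n^{-2})$. So the expected number of length-$m$ strings that are accepted and certified on $M$ is $(1-O(K^{-2}))n$. Corollary~\ref{cor_transfer}(a) transfers these bounds to $M^*$.
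\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem_spread}]
The statement on heavy cells is Corollary~\ref{cor_transfer}(b). For the other statement, fix $Z$ and first let $P$ be uniform in $\bits^m$. Its pieces are independent and uniform.

No memory certifies more than $2^k$ of the $2^{2k}$ possible pieces. By Markov's inequality, a piece fails to be unlikely with probability at most $2^{-k}n^{1/4}\le n^{-3/4}$.

Every $Y$ has $|N(Y)|\le Dn^{1/4}\le Kn^{1/4}$. Each test of a uniform $Y$ is a uniform short query. So for a fixed light cell $c$, Markov's inequality gives
\[
\Pr_Y[c\in N(Y)]\le n^{1/4}\cdot3m\cdot\frac{2K^7}n\le2K^8n^{-3/4}.
\]
Thus two given pieces have a common light near cell with probability at most $2K^9n^{-1/2}$. As $g\le K\le n^{1/30}$, a uniform $P$ fails to be spread with probability $O(K^{11}n^{-1/2})=O(K^{-2})$.

Now consider the windows. Those whose starting positions are congruent modulo $m$ are independent, so their mutual informations with $Z$ add up to at most $I(T;Z)$. By Lemma~\ref{lem_pub}(b), the average of $I(X;Z)$ over all windows $X$ is $O(mK^{-5})=O(K^{-4})$. By Pinsker's inequality and concavity, $(X,Z)$ is on average within distance $O(K^{-2})$ of $(P,Z)$, with $P$ uniform and independent of $Z$. So the expected number of windows that are not spread is $O(nK^{-2})$. Every length-$m$ string accepted on $M$ is a window. Apply Corollary~\ref{cor_transfer}(a) to the set of strings that are not spread.
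\end{proof}

The next proof is where we isolate the $\ell$-th probe.

\begin{proof}[Proof of Lemma~\ref{lem_stable}]
We will show that
\begin{equation}\label{eqn_stable}
\E\sum_{\text{matches }P}\ \sum_{c\notin\probe(P)}(1-\rho_c(P))\le3nK^{-2}.
\end{equation}
The lemma then follows from Markov's inequality and $\prod_c\rho_c\ge1-\sum_c(1-\rho_c)$.

Run the experiment on $x=M^*$. Let $\mathcal E$ be the event that $W=W(u,x)$ is a match, the $\ell$-th cell exists and lies outside $\probe(W)$, and $x'$ does not certify $W$. Every match $P$ equals $W(u,x)$ for exactly one $u$. Every cell with $\rho_c(P)<1$ is the $\ell$-th cell of that scan for exactly one $\ell$. So the left side of~\eqref{eqn_stable} equals $2^kD\Pr[\mathcal E]$.

When $\mathcal E$ holds, the query $W$ does not see the change, so it accepts on $x'$. Hence
\[
\Pr[\mathcal E]\le\Pr[\,W(u,x)\text{ is accepted but not certified on }x'\,].
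\]
Fix $Z$, $u$ and $\ell$. The existence and the address of the $\ell$-th cell are determined by the cells read before it, and $x$ and $x'$ agree on those. In the $\ell$-th cell they hold two independent uniform values, and elsewhere they are equal. Therefore $(x,x')$ and $(x',x)$ have the same distribution, and
\[
\Pr[\mathcal E]\le\Pr[\,W'=W(u,x')\text{ is accepted but not certified on }x\,].
\]

The last event is determined by the transcript. If the experiment runs on the real memory $M$, this event implies that $W'$ is an uncertified window that starts with $u$. By~\eqref{eqn_uncert}, that has probability at most $nK^{-3}2^{-k}$. Lemma~\ref{lem_pub}(a) now gives
\[
2^kD\Pr[\mathcal E]\le D(nK^{-3}+2^kK^{-7})\le3nK^{-2}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem_smooth}]
Let $S_c$ be the set of short queries that probe $c$ on $M^*$. By Corollary~\ref{cor_transfer}(b), we may discard the segments whose tests probe a heavy cell.

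\paragraph{Few queries reach the cells of a segment.}
Fix $Z$, a string $Y$, and an execution of its tests that certifies $Y$ and probes no heavy cell. Let $R$ be the set of unpublished cells probed in this execution. The cells outside $R$ are still uniform, apart from the published ones. Whether a query ever probes a cell of $R$ depends only on the contents outside $R$. So fixing the execution does not change the probability of that event, and
\[
\E\Bigl|\bigcup_{c\in R}S_c\Bigr|\le|R|\cdot2^k\cdot\frac{2K^7}n\le4K^{12}.
\]
Thus some $c\in R$ has $|S_c|>K^{14}$ with probability at most $4K^{-2}$. The segments have weight $O(1)$, so we may discard those for which this happens.

\paragraph{Few segments depend on one cell.}
Now fix $Z$, a cell $c$, and the contents of all other cells. This determines $S_c$, and it determines $\rho_c(Y)$ for every $Y\in\bits^{2k}$. Suppose $|S_c|\le K^{14}$. Call $Y$ a \emph{candidate} if $\rho_c(Y)>0$ and some test of $Y$ is in $S_c$. We claim that there are at most $K^{30}$ candidates.

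Let $S^+$ consist of the strings in $S_c$ and those obtained from them by flipping the first bit or the last bit. Then $|S^+|\le3K^{14}$, and every candidate has a substring in $S^+$. Record its leftmost and rightmost such substrings, with their offsets. The offsets differ by at most $k$, so the two substrings cover an interval of $Y$ without a gap.

For a length-$k$ substring further to the left or right, all three tests lie outside $S_c$. Their answers do not depend on the content of $c$. As in Claim~\ref{cl_unique}, these answers determine the rest of $Y$ one bit at a time. So the record determines the candidate, and there are at most $((k+1)\cdot3K^{14})^2\le K^{30}$ records.

Over the random content of $c$, a candidate $Y$ is certified with probability $\rho_c(Y)$. The expected number of certified candidates with $\rho_c(Y)<K^{-32}$ is therefore at most $K^{-2}$.

If a segment that we have not discarded has $\rho_c(Y)<K^{-32}$, then its tests probe $c$. So $|S_c|\le K^{14}$, and it is a certified candidate for $c$. Summing over the $s\le n$ cells shows that these segments have weight at most $K^{-2}$.
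\end{proof}

\section{A Trade-Off Between Redundancy and Query Time}\label{sec_trade}

When $t_m\le\delta m/\log n$, the addresses probed by a long query are cheap compared with the pattern. We can then use an encoding argument like that of~\cite{LY20} directly on the real memory. We delete the cells probed by a random set $Q_\pub$ of occurring patterns, and show that the other cells still hold much of the information in these patterns.

\begin{proof}[Proof of Theorem~\ref{thm_trade}]
Let $\delta$ be a small constant. The constants hidden in $O(\cdot)$ below do not depend on it. We have $\log n\le\delta m$, so Fact~\ref{fact_text} applies. We may assume $r\le n$, and thus $s\le n$. In this proof, short queries have length $k:=\lceil\log(n/\delta)\rceil$.

Let $X_1,\dots,X_g$ be the first $g:=\lfloor n/m\rfloor$ consecutive blocks of length $m$ of the uniformly random text. Set
\[
\Lambda:=\frac{wt_m}{\delta m},\qquad L:=\frac{wt}{\delta^2},\qquad p:=\frac\delta{t\Lambda}=\frac{\delta^2m}{w\,t\,t_m}\le\delta^2.
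\]
A cell is \emph{busy} if it is probed by the query $X_j$ for more than $\Lambda$ indices $j$, or by more than $L$ short queries. There are at most $gt_m/\Lambda+2^kt/L\le3\delta n/w$ busy cells. The list $B$ of their addresses and contents has $H(B)=O(\delta n)$.

Let $J$ contain each index $j$ independently with probability $p$, and let $Q_\pub:=(X_j)_{j\in J}$. All entropies below are conditioned on $J$. Thus $H(Q_\pub)=pgm$. Since the blocks are independent, the chain rule gives
\[
I(Q_\pub;B)\le p\sum_jI(X_j;B\mid X_1,\dots,X_{j-1})\le pH(B)=O(\delta pn).
\]

Let $A$ list, for each $j\in J$, the addresses probed by the query $X_j$, with a flag on the busy ones. Then $H(A)=O(pgt_m\log n)=O(\delta pn)$. Let $F_j$ be the set of unflagged cells in list $j$, and let $F:=\bigcup_{j\in J}F_j$. Write $M_F$ and $M_{-F}$ for the contents inside and outside $F$. Together they have $n+r$ bits, so
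\begin{equation}\label{eqn_mi}
I(M_F;M_{-F}\mid A)\le n+r-H(M\mid A)\le r+2+O(\delta pn).
\end{equation}

Let $V$ be the contents of the flagged cells. It is a function of $(A,B)$, so $H(Q_\pub\mid A,V)\ge pgm-O(\delta pn)$. Given $A$, $V$ and $M_F$, we can list the queries of length $m$ that accept while probing only cells named in $A$. There are at most $n$ of them, and they include all of $Q_\pub$. Thus $H(Q_\pub\mid A,V,M_F)\le pg\log n\le\delta pn$, and
\begin{equation}\label{eqn_inside}
I(Q_\pub;M_F\mid A,V)\ge pgm-O(\delta pn).
\end{equation}

It remains to show that $(A,M_{-F})$ also reveals much about $Q_\pub$. A short query is \emph{stuck at} $c$ if $c$ is the first cell of $F$ that it probes. From $(A,M_{-F})$, a decoder learns for each short query either its answer or the cell at which it is stuck. Fix $j$ and condition on $j\in J$. Let $O_j$ be the set of short queries stuck at a cell of $F_j$. Then $|O_j|\le t_mL\le K/\delta^2$.

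\paragraph{Encoding.}
Call a position of $X_j$ \emph{covered} if it lies in an occurrence, within $X_j$, of a string of $O_j$. Take a minimal family of these occurrences that covers the same positions. No position lies in three of them, so the family has at most $2m/k$ members.

For an uncovered position $i\ge k$, consider the short query formed by the preceding $k-1$ bits followed by $0$. \emph{Predict} that bit $i$ is $0$ if this query accepts without getting stuck, and predict $1$ otherwise. The encoding of $X_j$ consists of
\begin{enumerate}
\item the offsets of the members of the family;
\item the index in $O_j$ of each member;
\item the first $k-1$ bits of $X_j$;
\item the set of uncovered positions at which the prediction is wrong.
\end{enumerate}

\paragraph{Decoding.}
The first three items give the covered positions and the start of $X_j$. The decoder fills in the other positions from left to right, computing each prediction and correcting it with the last item.

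\paragraph{Analysis.}
Let $H_2$ be the binary entropy function. The first item has entropy at most $mH_2(2/k)=o(m)$. The second has entropy at most $(2m/k)\log(1+K/\delta^2)\le m/15+o(m)$. The third has at most $2\delta m$ bits.

A prediction can be wrong in two ways. If the true bit is $1$, then the length-$k$ substring ending at $i$, with its last bit flipped, occurs in $T$. This has probability at most $\delta$ by Fact~\ref{fact_text}(a). If the true bit is $0$, then the substring ending at $i$ is stuck. It is not in $O_j$, because $i$ is uncovered. So it probes a non-busy cell that is also probed by $X_{j'}$ for some $j'\in J\setminus\{j\}$. For every fixed $T$, this has probability at most $t\Lambda p=\delta$. The last item therefore has entropy at most $mH_2(2\delta)$.

For small $\delta$ the total is at most $m/2$, so $H(Q_\pub\mid A,M_{-F})\le pgm/2$. Since $V$ is also a function of $(A,M_{-F})$, inequality~\eqref{eqn_inside} gives
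\begin{align*}
I(M_F;M_{-F}\mid A)&\ge I(M_F;M_{-F}\mid A,V)\\
&\ge I(M_F;Q_\pub\mid A,V)-H(Q_\pub\mid A,M_{-F})\ \ge\ pgm/2-O(\delta pn).
\end{align*}
Comparing with~\eqref{eqn_mi}, we get $r+2\ge pn/4$ for small enough $\delta$. As $pn\ge\delta^2n/K$ tends to infinity, the theorem follows.
\end{proof}

\appendix

\section{A Matching Upper Bound}\label{app_upper}

We prove Theorem~\ref{thm_upper} by running the backward search of the FM-index on phrases of about $\log w$ bits. Hong et al.~\cite{HOK23} also search by phrases, using an index of the parsed text next to an ordinary FM-index. To keep the redundancy small, we store the phrase index alone. Our phrase boundaries play the role of a synchronizing set~\cite{KK19}, and we choose them by the ruling-set method of~\cite{AGLP89}.

Assume that $C$ is an integer. Let $b:=\lfloor(\log w)/10\rfloor$ and $h:=4b^2+2b$. Then $2^h\le n^{0.045}$.

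\paragraph{Anchors.}
The \emph{name} of a position in a string is the substring of length $2b$ that starts there. Initially, a position is \emph{live} if it has a name with no period at most $b$. For $a=1,\dots,2b$, round $a$ simultaneously kills every live position whose name has $a$-th bit $1$ and which is within distance $b$ of a live position whose name has $a$-th bit $0$.

Two survivors within distance $b$ would have the same name, which would then have a period at most $b$. So survivors are more than $b$ apart. Each position killed in a round is within distance $b$ of one that survives that round. So every initially live position is within distance $2b^2$ of a survivor.

The survival of position $i+2b^2$ depends only on the $h$ bits starting at $i$. Call $i$ an \emph{anchor} of a string if these $h$ bits lie in the string and $i+2b^2$ survives.

If a string has no anchor, remove $4b^2$ bits from each end. Every length-$2b$ substring of the remainder has a period at most $b$. The Fine--Wilf theorem~\cite{FW65} says that a string with periods $p,p'$ and length at least $p+p'-1$ has period $\gcd(p,p')$. Applying it to the overlaps of consecutive substrings shows that a period at most $b$ of the first one extends to the whole remainder. Hence there are at most $2^{8b^2+2b}\le2^{2h}$ anchor-free strings of any given length.

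Call a string \emph{simple} if its length is at most $\sqrt n$ and it has no anchor once its first and last bits are deleted. There are at most $n^{0.6}$ simple strings.

\paragraph{Table construction.}
Mark position $n+1$ of $T$. Going from right to left, mark $i$ if it is an anchor or if the nearest mark to its right is $i+b$. Finally, mark position $1$. The marks cut $T$ into \emph{phrases} of length at most $b$.

Sort the marks by the suffixes of $T$ that start at them, and call the sorted marks \emph{rows}. The \emph{label} of a row is the phrase just before its mark; it is empty for position $1$. There are fewer than $2w^{0.1}$ possible labels. Let $\mathrm{rank}_Q(x)$ be the number of rows with label $Q$ among the first $x$ rows.

We store the labels with the following result~\cite[Theorem~8]{Pat08}. Consider a complete $\beta$-ary tree over an array of length $\lambda$. Each node has a value in a set $\Gamma$, determined at a leaf by its array entry and at an internal node by the values of its children. Suppose $\beta=O(w/\log(\lambda+|\Gamma|))$. Given the root value $\varphi$, the array can be stored in $\log\mathcal N(\varphi)+2$ bits, where $\mathcal N(\varphi)$ is the number of arrays with that root value. A descent from the root that sees the values of the children at each step takes $O(\log_\beta\lambda)$ probes. The lookup tables do not depend on the array, so they are free in our model.

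Take $\beta:=\lfloor\sqrt w\rfloor$ and $\lambda:=\beta^{2C+6}$. Cut the rows into chunks of $\lambda$ rows, padding the last one. Store each chunk as above, where the value of a node is the vector of label counts below it. This is allowed since $\log|\Gamma|=O(w^{0.1}\log w)$.

Each chunk also has a header of $O(w^{0.1})$ words. It holds the root value and the location of the chunk. For each string $Q$ of length at most $b$, it holds the number of earlier rows whose label equals $Q$, and the number whose label ends with $Q$. We can now count the rows of either kind in any interval with $O(1)$ probes.

Last, we store a table with $O(1)$ words for each simple string. The entry holds its number of occurrences, the interval of rows whose suffixes start with it, and an offset defined below.

\paragraph{Space usage.}
Call a chunk \emph{regular} if it has no padding, contains neither of the first two marks of $T$, and all its suffixes start with the same $h$ bits $y$. At most $2^h+h+3$ chunks are not regular, and each takes $O(\lambda b)$ bits.

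In a regular chunk, the label of a row is the shortest nonempty string $Q$ preceding its mark such that $|Q|=b$ or $Qy$ starts with an anchor. So no label in the chunk is a proper suffix of another, and Kraft's inequality gives $\sum_Q2^{-|Q|}\le1$ over its distinct labels. If label $Q$ appears $n_Q$ times, then
\[
\mathcal N(\varphi)\prod_Q2^{-|Q|n_Q}\le\Bigl(\sum_Q2^{-|Q|}\Bigr)^\lambda\le1.
\]
The chunk therefore takes at most two bits more than the total length of its labels. All labels together have length $n$. The total space is
\[
n+O(nw^{1.1}/\lambda)+O(2^h\lambda b)+O(n^{0.6}w)\le n+n/w^C.
\]

\paragraph{Query algorithm.}
If $P$ has no anchor, it is simple and the table gives the answer. Otherwise let $V_0$ be the suffix of $P$ that starts at its last anchor. It is simple, so the table gives its interval of rows. Mark this anchor, and continue marking leftwards in $P$ at anchors and at distance $b$ from the previous mark. This gives
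\[
P=P_0\,Q_e\cdots Q_1\,V_0,
\]
where the $Q_i$ are phrases and $P_0$, which may be empty, contains no mark. A phrase shorter than $b$ starts at an anchor, so $e=O(1+m/b)$.

Let $V_i:=Q_iV_{i-1}$. In any occurrence of a string in $T$, the marks at or to the left of one of its anchors are determined by the string itself, apart from the extra mark at position $1$ of $T$. In particular, every occurrence of $V_i$ starts at a mark.

Suppose we know the interval $(x,y]$ of rows that start with $V=V_{i-1}$. If it is empty, we return $0$. Otherwise let $Q=Q_i$, and let $U$ be the shortest prefix of $V$ that has an anchor. The only possible anchors of $QU$ are its first position and the start of its last $h$ bits. So $QU$ is simple. Marking it from its last anchor shows that the string $QU$ determines $Q$. It also shows that every occurrence of $QU$ starts at a mark, with the next mark $|Q|$ positions later.

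Moving from a mark to the previous mark is therefore an order-preserving bijection from the rows that start with $U$ and have label $Q$ onto the rows that start with $QU$. The rows that start with any given string are consecutive. So the bijection has the form $z\mapsto\mathrm{off}(QU)+\mathrm{rank}_Q(z)$, and $\mathrm{off}(QU)$ is the offset that we store in the table. Since $U$ is a prefix of $V$, the interval for $V_i$ is
\[
\bigl(\mathrm{off}(QU)+\mathrm{rank}_Q(x),\ \mathrm{off}(QU)+\mathrm{rank}_Q(y)\bigr].
\]

Finally, the occurrences of $P$ correspond to the rows in the interval for $V_e$ whose label ends with $P_0$, and we count these. Each step takes $O(1)$ probes, for a total of $O(1+m/\log w)$. This proves Theorem~\ref{thm_upper}. \qed

\end{document}
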